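# Stability suffices: optimal rates for adaptive discontinuous Galerkin, C⁰ interior penalty and Argyris methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard adaptive loop for interior penalty and local discontinuous Galerkin methods converges linearly and with optimal rates. This holds for every penalty parameter for which the method is uniformly stable, and for every Dörfler parameter θ ∈ (0,1). The same theorem covers the C⁰ interior penalty method and the standard, non-nested Argyris element for the biharmonic equation. The main step is a counting theorem: along any sequence of refinements, only boundedly many steps can refine a region on which the estimator exceeds a given fraction of its initial value.

## 1. Introduction

The optimality theory of adaptive finite element methods relies on nested spaces and a fixed bilinear form. In a discontinuous Galerkin (dG) method the form depends on the mesh, and the penalty on the jumps of a fixed function grows under refinement. It has been an open problem whether a penalty that is just large enough for stability gives linear convergence and optimal rates.

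### Best previously known results

* **Large penalties.** For the symmetric interior penalty method (SIPG), error reduction is due to Karakashian and Pascal [17] and to Hoppe, Kanschat and Warburton [15]. Bonito and Nochetto [2] proved optimal rates for small θ. These proofs need a penalty so large that the other residuals dominate the jumps.
* **Stable penalties.** Gudi and Guzmán [14] proved contraction for weakly penalized methods of lowest order, and recorded the standard methods as open. Kreuzer and Georgoulis [18] proved convergence without a rate for all coercive penalties. Their result includes the nonsymmetric (NIPG) and local (LDG) methods.
* **Fourth order.** Dominicus, Gaspoz and Kreuzer [8] proved convergence without a rate for the quadratic C⁰ interior penalty method. They stress that this technique gives neither linear convergence nor optimal rates. For the Argyris element, Carstensen and Hu [4] proved optimal rates after enlarging the spaces to make them nested.
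* **General theory.** Feischl [10] derived a relaxed quasi-orthogonality from inf-sup stability. Gantumur [12] and Feischl and Niederkofler [11] simplified and extended this, for Galerkin methods with nested spaces and a fixed operator. Diening and Storn [7] removed the smallness condition on θ for conforming Lagrange elements for the Poisson problem.

### What is new

Theorem 1 gives linear convergence and optimal rates, for every θ ∈ (0,1), for the following unmodified methods.

| Equation | Method | Condition |
|---|---|---|
| diffusion | SIPG | uniform coercivity, or just uniform inf-sup stability |
| diffusion | incomplete interior penalty (IIPG) | uniform coercivity |
| diffusion | NIPG, LDG | any positive penalty |
| biharmonic | C⁰ interior penalty | as for SIPG |
| polyharmonic | symmetric interior penalty dG | as for SIPG |
| biharmonic | standard quintic Argyris | none |

Except in the last row, the dimension and the polynomial degree are arbitrary.

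We use conforming bisection meshes, piecewise constant diffusion coefficients and exact solves. Hanging nodes and more general coefficients, which [2] allows for large penalties, are not treated. Our constants depend on the stability constant and are not sharp.

### The approach

We start from an idea of Li [19] for mixed elasticity. There, extra continuity at vertices destroys nestedness. Li drops it, works in a larger nested space of piecewise polynomials, and compares two meshes through a local operator that is the identity away from the refined region.

We drop *all* continuity, and we do so only in the analysis. The broken polynomial spaces are nested. Constraints and penalties become local operations on them, which change only near refined elements. We show that these changes are square summable for each fixed function. A Neumann series then transfers enough of this property to the discrete solutions, with no smallness condition.

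## 2. Setting and main theorem

### 2.1 Meshes

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Let $\mathcal T_0$ be a conforming simplicial mesh satisfying the matching condition of [20] for newest vertex bisection.

Let $\mathbb F$ be the set of all simplices obtained from $\mathcal T_0$ by repeated bisection, including those of $\mathcal T_0$. Two simplices of $\mathbb F$ are nested or have disjoint interiors. For $\mathcal M\subset\mathbb F$, the set $\mathbb F(\mathcal M)$ consists of the elements of $\mathcal M$ and their descendants. Let $\mathbb T$ be the set of conforming meshes of $\Omega$ with elements in $\mathbb F$. Write $\mathcal T\le\mathcal T'$ if $\mathcal T'$ refines $\mathcal T$, and put $h_K=|K|^{1/d}$.

We use the following standard facts [1, 20]. The simplices of $\mathbb F$ fall into finitely many similarity classes. For $\mathcal M\subset\mathcal T$ there is a coarsest mesh $\operatorname{refine}(\mathcal T,\mathcal M)\ge\mathcal T$ in $\mathbb T$ containing no element of $\mathcal M$. If $\mathcal T_{k+1}=\operatorname{refine}(\mathcal T_k,\mathcal M_k)$ for $k\ge0$, then

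$$\#\mathcal T_\ell-\#\mathcal T_0\le C_{\rm cl}\sum_{k<\ell}\#\mathcal M_k. \tag{1}$$

Let $\mathcal N_{\mathcal T}(\mathcal M)$ be the set of elements of $\mathcal T$ that touch an element of $\mathcal M$, and let $\mathcal N^r_{\mathcal T}$ be its $r$-th iterate. We omit the mesh when it is clear. For fixed $r$:

* **(P1)** The union of the patches $\mathcal N^r_{\mathcal T}(K)$, over all meshes $\mathcal T$ containing $K$, has uniformly bounded cardinality.
* **(P2)** If $\mathcal T\le\mathcal T'$ and $K\in\mathcal T\setminus\mathcal N^r_{\mathcal T}(\mathcal T\setminus\mathcal T')$, then $K\in\mathcal T'$ and $\mathcal N^r_{\mathcal T'}(K)=\mathcal N^r_{\mathcal T}(K)$.
* **(P3)** If $\mathcal T_1\le\mathcal T_2\le\cdots$, each simplex lies in $\mathcal N^r_{\mathcal T_k}(\mathcal T_k\setminus\mathcal T_{k+1})\cup(\mathcal T_{k+1}\setminus\mathcal T_k)$ for a uniformly bounded number of indices $k$.

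For (P1), all simplices in question have size comparable to $h_K$ and lie within distance $Ch_K$ of $K$, and simplices of comparable size have bounded overlap. Property (P2) holds because $\mathcal N_{\mathcal T}(K)$ covers a neighbourhood of $K$ in $\overline\Omega$. Property (P3) follows from (P1), since each simplex is created at most once and bisected at most once.

### 2.2 The problem and the estimator

Fix integers $p\ge m\ge1$. Let $U=H_0^m(\Omega)$ with the Hilbert norm $|v|_m=\|D^mv\|$, where $D^m$ is the full tensor of derivatives of order $m$. The dual norm is $\|\cdot\|_*$. For $f\in L^2(\Omega)$, let $u\in U$ solve

$$(AD^mu,D^mv)=(f,v)\qquad\text{for all }v\in U.$$

If $m=1$, then $A$ is a symmetric positive definite matrix, constant on each element of $\mathcal T_0$. If $m\ge2$, then $A$ is the identity.

Let $P_{\mathcal T}$ be the space of discontinuous piecewise polynomials of degree at most $p$. Derivatives of such functions are taken elementwise. Put

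$$\sigma_m(v)=AD^mv,\qquad \sigma_i(v)=-\operatorname{div}\sigma_{i+1}(v),\qquad Lv=\sigma_0(v).$$

Each face $F$ has a unit normal $\mathbf n$, a jump $[\cdot]$ and an average $\{\cdot\}$, with the usual sign convention. On $\partial\Omega$, the normal points outward and both jump and average equal the trace. For $v\in P_{\mathcal T}$ and $g\in L^2(\Omega)$, define

$$
\begin{aligned}
j_{\mathcal T}(v;K)^2&=\sum_{i<m}h_K^{2(i-m)+1}\|[D^iv]\|_{\partial K}^2,\\
\mu_{\mathcal T}(v;K)^2&=j_{\mathcal T}(v;K)^2+\sum_{i<m}h_K^{2(m-i)-1}\|[\sigma_{i+1}(v)]\mathbf n\|_{\partial K\cap\Omega}^2,\\
\eta_{\mathcal T}(v,g;K)^2&=\mu_{\mathcal T}(v;K)^2+h_K^{2m}\|g-Lv\|_K^2 .
\end{aligned}
$$

The dG norm on $P_{\mathcal T}+U$ has local contributions $|||v|||_{\mathcal T,K}^2=|v|_{m,K}^2+j_{\mathcal T}(v;K)^2$.

For every local quantity, replacing $K$ by a set of elements means taking the $\ell^2$ sum over that set. Omitting $K$ means summing over the whole mesh.

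### 2.3 The methods

For $w\in P_{\mathcal T}$ and $v\in P_{\mathcal T}+U$, set

$$
\begin{aligned}
a^0_{\mathcal T}(w,v)&=(AD^mw,D^mv)-\sum_F\sum_{i<m}\langle\{\sigma_{i+1}(w)\}\mathbf n,[D^iv]\rangle_F\\
&=(Lw,v)+\sum_{F\not\subset\partial\Omega}\sum_{i<m}\langle[\sigma_{i+1}(w)]\mathbf n,\{D^iv\}\rangle_F .
\end{aligned}\tag{2}
$$

The second line is elementwise integration by parts.

A *method* consists of subspaces $V_{\mathcal T}\subset P_{\mathcal T}$ and bilinear forms $a_{\mathcal T}=a^0_{\mathcal T}+\sum_{K\in\mathcal T}c_{\mathcal T,K}$. We assume the following, uniformly in $\mathcal T\in\mathbb T$.

**(H1) Local constraints.** There is a linear projection $Q_{\mathcal T}$ of $P_{\mathcal T}$ onto $V_{\mathcal T}$. The polynomial $(Q_{\mathcal T}v)|_K$ depends only on the patch $\mathcal N(K)$ and on $v$ there, and
$$h_K^{-m}\|v-Q_{\mathcal T}v\|_K\le C\mu_{\mathcal T}(v;\mathcal N(K)).$$

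**(H2) Local stabilization.** The number $c_{\mathcal T,K}(w,v)$ depends only on $\mathcal N(K)$ and on $w,v$ there, and
$$|c_{\mathcal T,K}(w,v)|\le C\mu_{\mathcal T}(w;\mathcal N(K))\,|||v|||_{\mathcal T,\mathcal N(K)}.$$

**(H3) Stability.** For some $\alpha>0$, one of the following holds for all meshes:

* (a) $a_{\mathcal T}(v,v)\ge\alpha|||v|||_{\mathcal T}^2$ on $V_{\mathcal T}$;
* (b) $a_{\mathcal T}$ is symmetric on $V_{\mathcal T}$, with inf-sup constant at least $\alpha$ in the dG norm.

Constants hidden in $\lesssim$ and $\simeq$ depend only on $\Omega,\mathcal T_0,A,m,p$ and the constants in (H1)–(H3).

Let $u_{\mathcal T}\in V_{\mathcal T}$ solve $a_{\mathcal T}(u_{\mathcal T},v)=(f,v)$ for all $v\in V_{\mathcal T}$. Put $\eta_{\mathcal T}(K)=\eta_{\mathcal T}(u_{\mathcal T},f;K)$. Along a sequence of meshes we abbreviate the subscript $\mathcal T_k$ to $k$.

**Algorithm.** For $\ell=0,1,\dots$, compute $u_\ell$, choose $\mathcal M_\ell\subset\mathcal T_\ell$ with

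$$\eta_\ell(\mathcal M_\ell)^2\ge\theta\,\eta_\ell^2, \tag{3}$$

and set $\mathcal T_{\ell+1}=\operatorname{refine}(\mathcal T_\ell,\mathcal M_\ell)$.

### 2.4 The main theorem

Let $\Pi_K$ and $\pi_K$ be the $L^2(K)$ projections onto $\mathbb P_p$ and $\mathbb P_{p-m}$. Their piecewise versions are $\Pi_{\mathcal T}$ and $\pi_{\mathcal T}$. Define

$$\operatorname{osc}(K)=h_K^m\|f-\pi_Kf\|_K,\qquad E(\mathcal T)^2=\sum_{K\in\mathcal T}\Big(\min_{q\in\mathbb P_p}|u-q|_{m,K}^2+\operatorname{osc}(K)^2\Big),$$

$$\|u\|_{\mathbb A_s}=\sup_{N\in\mathbb N_0}(N+1)^s\min\{E(\mathcal T):\mathcal T\in\mathbb T,\ \#\mathcal T-\#\mathcal T_0\le N\}.$$

These quantities do not depend on the method, and $E$ does not increase under refinement.

**Theorem 1.** *Assume (H1)–(H3).*

1. *For all $\mathcal T\in\mathbb T$, we have $\eta_{\mathcal T}\simeq|||u-u_{\mathcal T}|||_{\mathcal T}+\operatorname{osc}(\mathcal T)\simeq E(\mathcal T)$.*
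2. *For every $\theta\in(0,1]$ there are $C<\infty$ and $\varrho<1$, independent of $f$, such that*
$$\eta_{\ell+k}\le C\varrho^k\eta_\ell\qquad(\ell,k\ge0).$$
3. *Let $\theta\in(0,1)$, and let $\#\mathcal M_\ell$ be at most $C_{\rm mark}$ times the smallest cardinality allowed by (3). Then for every $s>0$ there is a constant $C$, independent of $f$ and $\ell$, such that*
$$|||u-u_\ell|||_\ell+\operatorname{osc}(\mathcal T_\ell)\le C\|u\|_{\mathbb A_s}(\#\mathcal T_\ell-\#\mathcal T_0+1)^{-s}.$$

*The same holds if the algorithm uses indicators that are elementwise uniformly equivalent to $\eta_{\mathcal T}(K)$.*

Estimates like part 1 are known for the standard methods [2, 13, 16]. Parts 2 and 3 are the new results.

### 2.5 Verification of the hypotheses

**Interior penalty methods.** Take $V_{\mathcal T}=P_{\mathcal T}$, $Q_{\mathcal T}=I$, and

$$a_{\mathcal T}(w,v)=a^0_{\mathcal T}(w,v)+\sum_F\sum_{i<m}\Big(\gamma h_F^{2(i-m)+1}\langle[D^iw],[D^iv]\rangle_F-\kappa\langle[D^iw],\{\sigma_{i+1}(v)\}\mathbf n\rangle_F\Big),$$

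where $h_F=\operatorname{diam}F$. The values $\kappa=1,0,-1$ give SIPG, IIPG and NIPG. Share each face term equally among the adjacent elements. Then (H2) follows from inverse estimates. NIPG satisfies (H3a) for every $\gamma>0$. In the other cases (H3) is the stability assumption on $\gamma$.

**LDG.** For $m=1$ and $V_{\mathcal T}=P_{\mathcal T}$, define $\mathcal Lv\in P_{\mathcal T}^d$ by $(\mathcal Lv,\tau)=\sum_F\langle[v],\{\tau\}\cdot\mathbf n\rangle_F$ for all $\tau\in P_{\mathcal T}^d$. The LDG form with central fluxes is

$$(A(\nabla w-\mathcal Lw),\nabla v-\mathcal Lv)+\sum_F\gamma h_F^{-1}\langle[w],[v]\rangle_F .$$

It equals $a^0_{\mathcal T}(w,v)-(A\mathcal Lw,\nabla v-\mathcal Lv)$ plus the penalty. Since $\|\mathcal Lv\|_K\lesssim j_{\mathcal T}(v;K)$, both (H2) and (H3a) hold for every $\gamma>0$.

**C⁰ interior penalty** [3]. Use the interior penalty form with $m=2$ and $\kappa=1$ on $V_{\mathcal T}=P_{\mathcal T}\cap H^1_0(\Omega)$. Let $Q_{\mathcal T}$ average at interior Lagrange nodes and set boundary values to zero. The standard bound $\|v-Q_{\mathcal T}v\|_K^2\lesssim h_K\sum_{F\cap K\ne\emptyset}\|[v]\|_F^2$ of [16] gives (H1).

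**Argyris.** Let $d=m=2$, $p=5$ and $c_{\mathcal T,K}=0$. Let $V_{\mathcal T}\subset H^2_0(\Omega)$ be the Argyris space. Then (H2) and (H3a) are immediate.

Define $Q_{\mathcal T}v$ by averaging each degree of freedom over the adjacent triangles, with two changes on $\partial\Omega$. Values and first derivatives are set to zero. The averaged Hessian at a boundary vertex is projected orthogonally onto the symmetric matrices $H$ with $H\mathbf t=0$ for the tangents $\mathbf t$ of both boundary edges. This defines a projection onto $V_{\mathcal T}$.

Each degree of freedom of $(v-Q_{\mathcal T}v)|_K$ is bounded by point values on edges touching $K$. These are values of $[v],[\nabla v],[D^2v]$ on interior edges and of $v,\nabla v,(D^2v)\mathbf t$ on boundary edges. Since $[D^2v]\mathbf t=\partial_{\mathbf t}[\nabla v]$ and $[D^2v]\mathbf n=[\sigma_2(v)]\mathbf n$, scaling and inverse estimates give (H1).

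The usual biharmonic indicators contain $[\partial_{\mathbf n}^2v]$ instead of $[D^2v]\mathbf n$. They are elementwise equivalent to ours, by the same tangential inverse estimate.

## 3. Parametrizing all discrete spaces by $U$

Define

$$S_{\mathcal T}=Q_{\mathcal T}\Pi_{\mathcal T}:U\to V_{\mathcal T}.$$

We show that these maps are uniformly bounded and uniformly surjective. For $w\in H^m(K)$, put

$$\nu_K(w)^2=\sum_{i<m}h_K^{2(i-m)}\big(\|D^iw\|_K^2+h_K\|D^iw\|_{\partial K}^2\big),\qquad e(w;K)=\nu_K(w-\Pi_Kw).$$

The trace inequality and the Bramble–Hilbert lemma give

$$e(w;K)+|w-\Pi_Kw|_{m,K}\lesssim\min_{q\in\mathbb P_p}|w-q|_{m,K}. \tag{4}$$

A function $w\in U$ has no jumps of order below $m$, so

$$j_{\mathcal T}(\Pi_{\mathcal T}w;K)\lesssim e(w;\mathcal N(K)). \tag{5}$$

For $v\in P_{\mathcal T}$, inverse estimates give

$$
\begin{aligned}
\eta_{\mathcal T}(v,0;K)&\lesssim j_{\mathcal T}(v;K)+|v|_{m,\mathcal N(K)},\\
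\eta_{\mathcal T}(v,0;K)+|||v|||_{\mathcal T,K}+\nu_K(v)&\lesssim h_K^{-m}\|v\|_{\mathcal N(K)}.
\end{aligned}\tag{6}
$$

They also show that $a_{\mathcal T}$ is uniformly bounded in the dG norm.

By (H1) and (4)–(6),
$$h_K^{-m}\|S_{\mathcal T}w-\Pi_{\mathcal T}w\|_K\lesssim\mu_{\mathcal T}(\Pi_{\mathcal T}w;\mathcal N(K))\lesssim|w|_{m,\mathcal N^2(K)}.$$
Applying (6) to this difference yields

$$
\begin{aligned}
\nu_K(w-S_{\mathcal T}w)+|||S_{\mathcal T}w|||_{\mathcal T,K}&\lesssim|w|_{m,\mathcal N^3(K)},\\
\eta_{\mathcal T}(S_{\mathcal T}w,g;K)&\lesssim\eta_{\mathcal T}(\Pi_{\mathcal T}w,g;\mathcal N^2(K)).
\end{aligned}\tag{7}
$$

Surjectivity comes from a moment-preserving conforming companion. Operators of this type are well known; see, for example, [21].

**Lemma 2.** *For each $v\in P_{\mathcal T}$ there is $J_{\mathcal T}v\in U$ with*

$$\Pi_{\mathcal T}J_{\mathcal T}v=v,\qquad |v-J_{\mathcal T}v|_{m,K}\lesssim j_{\mathcal T}(v;\mathcal N(K)).$$

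*In particular, $|J_{\mathcal T}v|_m\lesssim|||v|||_{\mathcal T}$, and $S_{\mathcal T}J_{\mathcal T}v=v$ if $v\in V_{\mathcal T}$.*

*Proof.* For a vertex $z$, let $\omega_z$ be its star, $h_z$ the diameter of the star, and $\lambda_z$ its hat function. Let $W_z$ consist of the piecewise polynomials of degree at most $p$ on $\omega_z$ whose jumps of order below $m$ vanish on all faces containing $z$, including boundary faces. Equivalence of norms on the quotient by $W_z$ gives $q_z\in W_z$ with

$$h_z^{-m}\|v-q_z\|_{\omega_z}\lesssim j_{\mathcal T}(v;\omega_z).$$

The constant is uniform because there are finitely many stars up to similarity. Indeed, a star has boundedly many elements, these come from finitely many similarity classes, and they are connected through faces since $\Omega$ is Lipschitz.

Next, mollify at radius $ch_z$ the indicator function of the $ch_z$-neighbourhood in $\mathbb R^d$ of $\{\lambda_z\ge1/(d+1)\}$. The resulting functions sum to at least one on $\overline\Omega$. Normalizing gives a smooth partition of unity $(\varphi_z)$ with $|D^i\varphi_z|\lesssim h_z^{-i}$ for $i\le m$. The Lipschitz constant of $\lambda_z$ on $\overline\Omega$ is $\lesssim h_z^{-1}$. Hence, for small fixed $c$, the function $\varphi_z$ vanishes near $\{\lambda_z=0\}$.

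It follows that $w=\sum_z\varphi_zq_z$ has no jumps of order below $m$ on any face, so $w\in U$. On $K$ we have $v-w=\sum_{z\in K}\varphi_z(v-q_z)$. Therefore

$$h_K^{-m}\|v-w\|_K+|v-w|_{m,K}\lesssim j_{\mathcal T}(v;\mathcal N(K)).$$

Finally, let $b_K$ be the product of the barycentric coordinates of $K$. Choose $q_K\in\mathbb P_p$ with $\Pi_K(b_K^mq_K)=\Pi_K(v-w)$. Then $b_K^mq_K\in H_0^m(K)$ and $|b_K^mq_K|_{m,K}\lesssim h_K^{-m}\|v-w\|_K$. Set $J_{\mathcal T}v=w+\sum_Kb_K^mq_K$. ∎

## 4. A square function estimate

For $w\in U$ and $g\in L^2(\Omega)$, define

$$\Gamma_{\mathcal T}(w,g;K)^2=\eta_{\mathcal T}(\Pi_{\mathcal T}w,g;K)^2+|w-\Pi_Kw|_{m,K}^2 .$$

This is a seminorm in $(w,g)$, and (4)–(6) give $\Gamma_{\mathcal T}(w,0)\lesssim|w|_m$.

For a fixed function, $\Gamma_{\mathcal T}$ controls the indicators of all finer meshes simultaneously.

**Lemma 3.** *Fix $\mathcal T\in\mathbb T$. For $K\in\mathbb F(\mathcal T)$, set*

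$$\beta_K(w,g)=e(w;K)+\sup_{\mathcal T'\ge\mathcal T,\ K\in\mathcal T'}\eta_{\mathcal T'}\big(\Pi_{\mathcal T'}w,g;\mathcal N^3_{\mathcal T'}(K)\big),$$

*with $\sup\emptyset=0$. Then for every $\mathcal M\subset\mathcal T$,*

$$\sum_{K\in\mathbb F(\mathcal M)}\beta_K(w,g)^2\lesssim\Gamma_{\mathcal T}\big(w,g;\mathcal N_{\mathcal T}^4(\mathcal M)\big)^2 .$$

*Proof.* Fix $K_0\in\mathcal T$.

*Step 1: approximation errors.* We first prove an estimate of Dorronsoro type [9]:

$$\sum_{K\in\mathbb F(K_0)}e(w;K)^2\lesssim|w-\Pi_{K_0}w|_{m,K_0}^2. \tag{8}$$

By scaling and Poincaré's inequality, $(w-\Pi_{K_0}w)|_{K_0}$ has an extension $z\in H^m(\mathbb R^d)$ with $|z|_{m,\mathbb R^d}\lesssim|w-\Pi_{K_0}w|_{m,K_0}$. For $K\subset K_0$ we have $e(w;K)=e(z;K)$.

The descendants of generation $n$ partition $K_0$ and have size $h_n=2^{-n/d}h_{K_0}$. Split $z=z'+z''$, where $z'$ contains the frequencies $h_n|\xi|\le1$. Since $p\ge m$, (4) gives $e(z';K)\lesssim h_n|z'|_{m+1,K}$.

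For $z''$, use $e(z'';K)\lesssim\nu_K(z'')$. Apply to $\phi=D^iz''$, $i<m$, the trace inequality

$$\|\phi\|_{\partial K}^2\lesssim h_n^{-1}\|\phi\|_K^2+h_n^{1/2}|\phi|_{H^{3/4}(K)}^2 .$$

The squared Slobodeckij seminorms over disjoint sets sum to at most the squared seminorm over $\mathbb R^d$. Plancherel's theorem therefore gives

$$\sum_{K\text{ of generation }n}e(z;K)^2\lesssim\int_{\mathbb R^d}\min\{(h_n|\xi|)^2,(h_n|\xi|)^{-1/2}\}\,|\xi|^{2m}|\hat z(\xi)|^2\,d\xi .$$

The sum of the minima over $n$ is bounded uniformly in $\xi$. This proves (8).

For $Z\in\mathbb F(\mathcal T)\setminus\mathcal T$ with parent $\hat Z$, put $w_Z=\Pi_Zw-\Pi_{\hat Z}w$ on $Z$ and $\delta_Z=h_Z^{-m}\|w_Z\|_Z$. Then $\delta_Z\lesssim e(w;\hat Z)$. So (8) also bounds the sum of $\delta_Z^2$ over $Z\subsetneq K_0$. On any $K\in\mathbb F(K_0)$,

$$\Pi_Kw=\Pi_{K_0}w+\sum_{K\subset Z\subsetneq K_0}w_Z. \tag{9}$$

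*Step 2: volume residuals.* The sizes $h_Z$ in (9) form a geometric sequence. The weighted Cauchy–Schwarz inequality gives

$$h_K^{2m}\|g-L\Pi_Kw\|_K^2\lesssim h_K^{2m}\|g-L\Pi_{K_0}w\|_K^2+\sum_{K\subset Z\subsetneq K_0}\Big(\frac{h_K}{h_Z}\Big)^{1/2}h_Z^{2m}\|Lw_Z\|_K^2 .$$

Sum over $K$, one generation at a time, and use $h_Z^m\|Lw_Z\|_Z\lesssim\delta_Z$. The total is at most a constant times

$$h_{K_0}^{2m}\|g-L\Pi_{K_0}w\|_{K_0}^2+\sum_{Z\subsetneq K_0}\delta_Z^2 .$$

*Step 3: flux jumps.* Fix $i<m$. Write $\sigma=\sigma_{i+1}$ and $t=2(m-i)-1\ge1$. Suppose $K\subset K_0$ and $K'$ share a face $F$ in some $\mathcal T'\ge\mathcal T$. The ancestor $K_0'\in\mathcal T$ of $K'$ lies in $\mathcal N_{\mathcal T}(K_0)$.

Insert (9) for $K$ and for $K'$ into the jump across $F$. If $K_0'=K_0$, the contributions of all common ancestors cancel. Otherwise $F$ lies in the common face of $K_0$ and $K_0'$. In both cases, each remaining $Z$ contains exactly one of $K$ and $K'$, so $F\subset\partial Z$. As in Step 2,

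$$h_K^t\|[\sigma(\Pi_{\mathcal T'}w)]\mathbf n\|_F^2\lesssim h_K^t\|[\sigma(\Pi_{\mathcal T}w)]\mathbf n\|_{F\cap\partial K_0}^2+\sum_Z\Big(\frac{h_K}{h_Z}\Big)^{1/2}h_Z^t\|\sigma(w_Z)\|_F^2 .$$

Both sides depend on $\mathcal T'$ only through the pair $(K,K')$. We bound the supremum over $\mathcal T'$ by the sum over all such pairs.

For each generation of $K$, the faces $F$ have bounded overlap, by (P1). Also $h_K\lesssim h_Z$. Thus a fixed $Z$ contributes at most a constant times $h_Z^t\|\sigma(w_Z)\|_{\partial Z}^2\lesssim\delta_Z^2$. Likewise, the first terms on the right sum to at most $C\mu_{\mathcal T}(\Pi_{\mathcal T}w;K_0)^2$.

*Step 4: conclusion.* The remaining jumps are controlled by (5), (P1) and (8). Altogether,

$$\sum_{K\in\mathbb F(K_0)}\Big(e(w;K)^2+\sup_{\mathcal T'\ge\mathcal T,\ K\in\mathcal T'}\eta_{\mathcal T'}(\Pi_{\mathcal T'}w,g;K)^2\Big)\lesssim\Gamma_{\mathcal T}(w,g;\mathcal N_{\mathcal T}(K_0))^2 .$$

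If $K\in\mathbb F(\mathcal M)$, then $\mathcal N^3_{\mathcal T'}(K)\subset\mathbb F(\mathcal N^3_{\mathcal T}(\mathcal M))$. By (P1), a given simplex occurs in such patches for boundedly many $K$. Summing over $K_0\in\mathcal N^3_{\mathcal T}(\mathcal M)$ proves the lemma. ∎

## 5. Residuals

For $w\in U$ and $g\in L^2(\Omega)$, define $R_{\mathcal T}(w,g)\in U^*$ by

$$\langle R_{\mathcal T}(w,g),v\rangle=(g,S_{\mathcal T}v)-a_{\mathcal T}(S_{\mathcal T}w,S_{\mathcal T}v).$$

For $v\in V_{\mathcal T}$ we have $a_{\mathcal T}(u_{\mathcal T}-S_{\mathcal T}w,v)=\langle R_{\mathcal T}(w,f),J_{\mathcal T}v\rangle$. Hence (H3) and Lemma 2 give

$$|||u_{\mathcal T}-S_{\mathcal T}w|||_{\mathcal T}\lesssim\|R_{\mathcal T}(w,f)\|_*. \tag{10}$$

**Lemma 4.** *For all $w,v\in U$ and $g\in L^2(\Omega)$, the following hold.*

*(a) Consistency:*
$$|\langle R_{\mathcal T}(w,g),v\rangle-(g,v)+(AD^mw,D^mv)|\lesssim\Gamma_{\mathcal T}(w,g)\,|v|_m .$$

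*(b) If $\mathcal T\le\mathcal T'$, then*
$$\|R_{\mathcal T'}(w,g)-R_{\mathcal T}(w,g)\|_*\lesssim\Gamma_{\mathcal T}\big(w,g;\mathcal N^6_{\mathcal T}(\mathcal T\setminus\mathcal T')\big).$$

*(c) If $\mathcal T\le\mathcal T_1\le\mathcal T_2\le\cdots$, then*
$$\sum_k\|R_{k+1}(w,g)-R_k(w,g)\|_*^2\lesssim\Gamma_{\mathcal T}(w,g)^2 .$$

*Proof.* Put $w_h=S_{\mathcal T}w$ and $\zeta=S_{\mathcal T}v-v$. Use the first line of (2) for $a^0_{\mathcal T}(w_h,v)$ and the second for $a^0_{\mathcal T}(w_h,\zeta)$. This gives

$$\langle R_{\mathcal T}(w,g),v\rangle=(g,v)-(A\pi_{\mathcal T}D^mw,D^mv)+\sum_{K\in\mathcal T}\rho_{\mathcal T,K}(v), \tag{11}$$

where

$$
\begin{aligned}
\rho_{\mathcal T,K}(v)={}&(g-Lw_h,\zeta)_K-\tfrac12\sum_{i<m}\langle[\sigma_{i+1}(w_h)]\mathbf n,\{D^i\zeta\}\rangle_{\partial K\cap\Omega}\\
&-c_{\mathcal T,K}(w_h,S_{\mathcal T}v)+(A(\pi_KD^mw-D^mw_h),D^mv)_K .
\end{aligned}
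$$

By (H1) and (H2), $\rho_{\mathcal T,K}$ depends on the mesh only through $\mathcal N^2_{\mathcal T}(K)$.

To bound the last term, write

$$\pi_KD^mw-D^mw_h=\pi_KD^m(w-\Pi_Kw)+D^m(\Pi_Kw-w_h).$$

Test the first summand with a polynomial tensor and integrate by parts once. Inverse estimates show that its $L^2(K)$ norm is $\lesssim e(w;K)$. The second summand is controlled by (H1). For the other three terms of $\rho_{\mathcal T,K}$, use (7) and (H2). We obtain

$$|\rho_{\mathcal T,K}(v)|\lesssim\big(e(w;K)+\eta_{\mathcal T}(\Pi_{\mathcal T}w,g;\mathcal N^3(K))\big)\,|v|_{m,\mathcal N^4(K)}. \tag{12}$$

Moreover,

$$\|D^mw-\pi_KD^mw\|_K\le|w-\Pi_Kw|_{m,K}. \tag{13}$$

Part (a) follows from (4) and (11)–(13).

Now let $\mathcal T\le\mathcal T_k\le\mathcal T_{k+1}$, and subtract (11) on the last two meshes. By (P2), the local terms cancel outside

$$\mathcal C_k=\mathcal N_k^2(\mathcal T_k\setminus\mathcal T_{k+1})\cup(\mathcal T_{k+1}\setminus\mathcal T_k).$$

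By (12) and the bounded overlap of patches within each mesh,

$$\|R_{k+1}(w,g)-R_k(w,g)\|_*^2\lesssim\|(\pi_{k+1}-\pi_k)D^mw\|^2+\sum_{K\in\mathcal C_k}\beta_K(w,g)^2 .$$

For (b), take $\mathcal T_k=\mathcal T$ and $\mathcal T_{k+1}=\mathcal T'$. The function in the first term vanishes outside $\mathcal T\setminus\mathcal T'$, and there its norm is bounded by (13). For the second term, apply Lemma 3 with $\mathcal M=\mathcal N^2_{\mathcal T}(\mathcal T\setminus\mathcal T')$.

For (c), sum over $k$. The $\pi_k$ are orthogonal projections onto nested spaces, so the first terms sum to at most $\|D^mw-\pi_{\mathcal T}D^mw\|^2$. The second terms are bounded by (P3) and Lemma 3. ∎

### Proof of Theorem 1, part 1

We prove the chain

$$E(\mathcal T)\lesssim|||u-u_{\mathcal T}|||_{\mathcal T}+\operatorname{osc}(\mathcal T)\lesssim\eta_{\mathcal T}\lesssim\Gamma_{\mathcal T}(u,f)\lesssim E(\mathcal T). \tag{14}$$

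The first inequality holds by definition.

For the second, let $w=J_{\mathcal T}u_{\mathcal T}$. Lemma 2 gives

$$R_{\mathcal T}(w,f)=0,\qquad\Gamma_{\mathcal T}(w,f;K)\lesssim\eta_{\mathcal T}(\mathcal N(K)). \tag{15}$$

Lemma 4(a) with $v=u-w$ yields $|u-w|_m\lesssim\eta_{\mathcal T}$. Also $|||w-u_{\mathcal T}|||_{\mathcal T}\lesssim j_{\mathcal T}(u_{\mathcal T})$ and $\operatorname{osc}(\mathcal T)\le\eta_{\mathcal T}$.

For the third, (6), (7), (10) and Lemma 4(a) give

$$\eta_{\mathcal T}\lesssim\eta_{\mathcal T}(S_{\mathcal T}u,f)+\|R_{\mathcal T}(u,f)\|_*\lesssim\Gamma_{\mathcal T}(u,f).$$

The fourth is the usual efficiency argument. Let $v=\Pi_{\mathcal T}u$. By (4) and (5), $|u-v|_m+j_{\mathcal T}(v)\lesssim E(\mathcal T)$. For $\phi\in U$, (2) gives

$$(AD^m(u-v),D^m\phi)=(f-Lv,\phi)-\sum_{F\not\subset\partial\Omega}\Lambda_F(\phi),\qquad\Lambda_F(\phi)=\sum_{i<m}\langle[\sigma_{i+1}(v)]\mathbf n,D^i\phi\rangle_F .$$

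Testing with $\phi=b_K^m\pi_K(f-Lv)$ shows that $h_K^m\|f-Lv\|_K\lesssim|u-v|_{m,K}+\operatorname{osc}(K)$.

For an interior face $F=K\cap K'$, take a ball $B\subset K\cup K'$ of radius $\simeq h_K$ centred at the barycentre of $F$. The same identity bounds the norm $\|\Lambda_F\|$ of $\Lambda_F$ on $H_0^m(B)$ by the error and oscillation on $K\cup K'$. It remains to bound the flux jumps by $\|\Lambda_F\|+j_{\mathcal T}(v;K)$. By scaling and finite dimensionality on the ball, it suffices to show that they vanish whenever $\|\Lambda_F\|$ and the jumps of order below $m$ on $F$ vanish.

For $m=1$ this is clear. For $m\ge2$, let $q$ be the difference of the polynomials $v|_K$ and $v|_{K'}$, and let $t$ be the signed distance to the hyperplane of $F$. Then $t^m$ divides $q$. Suppose $q=t^k\tilde q$ with $m\le k<2m$. Test with $\phi=t^{2m-1-k}\psi$, where $\psi\in C_c^\infty(B)$. Only the term $i=2m-1-k$ of $\Lambda_F(\phi)$ survives, and it is a nonzero multiple of $\int_F\tilde q\psi$. So $t^{k+1}$ divides $q$. By induction $t^{2m}$ divides $q$, and the flux jumps vanish. ∎

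Since $E$ is monotone, (14) gives a constant $C_{\rm mon}\ge1$ with

$$\eta_{\mathcal T'}\le C_{\rm mon}\,\eta_{\mathcal T}\qquad\text{for }\mathcal T\le\mathcal T'. \tag{16}$$

We also need a local version, which takes the place of discrete reliability.

**Lemma 5.** *If $\mathcal T\le\mathcal T'$, then $\eta_{\mathcal T'}(\mathcal T'\setminus\mathcal T)\lesssim\eta_{\mathcal T}(\mathcal N^7_{\mathcal T}(\mathcal T\setminus\mathcal T'))$.*

*Proof.* Let $w=J_{\mathcal T}u_{\mathcal T}$. By (6), (10) and $R_{\mathcal T}(w,f)=0$,

$$\eta_{\mathcal T'}(\mathcal T'\setminus\mathcal T)\lesssim\eta_{\mathcal T'}(S_{\mathcal T'}w,f;\mathcal T'\setminus\mathcal T)+\|R_{\mathcal T'}(w,f)-R_{\mathcal T}(w,f)\|_* .$$

Both terms are $\lesssim\Gamma_{\mathcal T}(w,f;\mathcal N^6_{\mathcal T}(\mathcal T\setminus\mathcal T'))$. For the first, use (7) and Lemma 3. For the second, use Lemma 4(b). Now apply (15). ∎

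## 6. The counting theorem

Lemmas 3 and 4 concern a fixed function $w$. The next lemma lets us replace the whole sequence of discrete solutions, up to a small error, by boundedly many fixed functions.

For a sequence $(z_k)_{k\ge1}$ in a Hilbert space, let

$$\operatorname{var}(z_k)=\sup_{k_1<k_2<\cdots}\Big(\sum_i\|z_{k_{i+1}}-z_{k_i}\|^2\Big)^{1/2}.$$

An *$n$-step sequence* is constant on each of at most $n$ intervals that partition $\mathbb N$.

**Lemma 6.** *Let $H$ be a real Hilbert space and $M\ge1$. Let $B_k$ be linear operators on $H$, let $Y_k$ be closed subspaces with $B_kY_k\subset Y_k$, and let $r_k\in Y_k$. Assume*

$$\|B_k\|\le M,\quad\|r_k\|\le M,\quad\operatorname{var}(r_k)\le M,\quad\operatorname{var}(B_ky)\le M\|y\|\ \text{ for all }y\in H.$$

*Assume also that one of the following holds for all $k$:*

* *(a) $(B_ky,y)\ge M^{-1}\|y\|^2$ on $Y_k$;*
* *(b) $B_k$ is self-adjoint and $\|B_ky\|\ge M^{-1}\|y\|$ on $Y_k$.*

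*Let $x_k\in Y_k$ solve $B_kx_k=r_k$. Then for every $\varepsilon>0$ there is an $n$-step sequence $(y_k)$ in $H$ with $\sup_k\|x_k-y_k\|\le\varepsilon$, where $n$ depends only on $\varepsilon$ and $M$.*

*Proof.* On $Y_k$ we have $\|I-M^{-3}B_k\|^2\le1-M^{-4}$ in case (a), and $\|I-M^{-2}B_k^2\|\le1-M^{-4}$ in case (b). Accordingly,

$$x_k=M^{-3}\sum_{i\ge0}(I-M^{-3}B_k)^ir_k\quad\text{or}\quad x_k=M^{-2}\sum_{i\ge0}(I-M^{-2}B_k^2)^iB_kr_k .$$

Truncation gives a polynomial $P$, depending only on $\varepsilon$, $M$ and the case, with $\|x_k-P(B_k)r_k\|\le\varepsilon/2$ for all $k$.

The sum of an $n$-step and an $n'$-step sequence is an $(n+n')$-step sequence. So it suffices to prove the following claim: for all $i\ge0$ and $\delta\in(0,1]$, the sequence $(B_k^ir_k)_k$ is uniformly within $\delta$ of an $n_i(\delta,M)$-step sequence.

Any sequence with variation at most $V$ is within $\delta$ of a step sequence with at most $1+V^2/\delta^2$ steps. To see this, start a new interval whenever the sequence moves by more than $\delta$ from its value at the start of the current interval. This proves the claim for $i=0$.

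Assume the claim for $i$, and approximate $(B_k^ir_k)$ within $\delta/(2M)$. On each interval the approximation is a fixed vector $y$ with $\|y\|\le M^{i+1}+1$. On that interval,
$$\|B_k^{i+1}r_k-B_ky\|\le\delta/2,\qquad\operatorname{var}(B_ky)\le M(M^{i+1}+1).$$
Subdivide the interval by the preceding observation, with tolerance $\delta/2$. This proves the claim for $i+1$. ∎

**Theorem 7 (counting theorem).** *For every $\varepsilon>0$ there is an integer $n_\varepsilon\ge1$ with the following property. For every $f\in L^2(\Omega)$ and every sequence $\mathcal T_1\le\mathcal T_2\le\cdots$ in $\mathbb T$,*

$$\#\big\{k:\ \eta_k\big(\mathcal N_k^7(\mathcal T_k\setminus\mathcal T_{k+1})\big)>\varepsilon\,\eta_1\big\}\le n_\varepsilon .$$

*Proof.* If $\eta_1=0$, all $\eta_k$ vanish by (16). Otherwise scale $f$ so that $\eta_1=1$. Then (14) and (16) give $\Gamma_k(u,f)\lesssim1$ for all $k$.

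*Step 1: equations on $U$.* Define $B_k:U\to U$ and $r_k\in U$ by

$$(B_ky,v)_U=a_k(S_ky,S_kv)=-\langle R_k(y,0),v\rangle,\qquad(r_k,v)_U=\langle R_k(u,f),v\rangle .$$

Let $Y_k=(\ker S_k)^\perp$. Both right-hand sides vanish for $v\in\ker S_k$. Hence $r_k\in Y_k$ and $B_kU\subset Y_k$.

An element $y\in Y_k$ has minimal norm among all preimages of $S_ky$. By (7) and Lemma 2,

$$|||S_ky|||_k\lesssim|y|_m\le|J_kS_ky|_m\lesssim|||S_ky|||_k .$$

Thus $S_k:Y_k\to V_k$ is an isomorphism, uniformly in $k$. Hypothesis (H3) therefore gives condition (a) or (b) of Lemma 6.

We have $\|B_k\|\lesssim1$ by (7), and $|r_k|_m\lesssim1$ by Lemma 4(a). Lemma 4(c), applied to arbitrary subsequences, gives

$$\operatorname{var}(r_k)\lesssim\Gamma_1(u,f)\lesssim1,\qquad\operatorname{var}(B_ky)\lesssim\Gamma_1(y,0)\lesssim|y|_m .$$

So Lemma 6 applies with $M\lesssim1$. Since $S_k$ is onto $V_k$, the equation $B_kx_k=r_k$ means that

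$$u_k=S_k(u+x_k).$$

Moreover $|x_k|_m\lesssim1$.

*Step 2: counting.* Let $\delta\in(0,1]$. Lemma 6 partitions $\mathbb N$ into at most $n(\delta,M)$ intervals. For each interval $I$ there is $y\in U$ with $|x_k-y|_m\le\delta$ for $k\in I$. In particular $|y|_m\lesssim1$.

Write $\mathcal R_k=\mathcal N_k^7(\mathcal T_k\setminus\mathcal T_{k+1})$. By (6) and (7),

$$\eta_k(\mathcal R_k)\le\eta_k(S_k(u+y),f;\mathcal R_k)+C_1\delta\qquad(k\in I).$$

The function $u+y$ is fixed on $I$. So (7), (P3) and Lemma 3 with base mesh $\mathcal T_1$ give

$$\sum_{k\in I}\eta_k(S_k(u+y),f;\mathcal R_k)^2\lesssim\sum_{K\in\mathbb F(\mathcal T_1)}\beta_K(u+y,f)^2\lesssim\Gamma_1(u+y,f)^2\lesssim1 .$$

Choose $\delta$ with $C_1\delta\le\varepsilon/2$. Then each interval contains at most $C\varepsilon^{-2}$ indices with $\eta_k(\mathcal R_k)>\varepsilon$. Summing over the intervals proves the theorem. ∎

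## 7. Linear convergence and optimal rates

### Proof of Theorem 1, part 2

Let $\varepsilon=\sqrt\theta/(2C_{\rm mon})$ and $n=n_\varepsilon$. Apply Theorem 7 to the adaptive meshes, starting from $\mathcal T_\ell$. Since $\mathcal M_k\subset\mathcal T_k\setminus\mathcal T_{k+1}$, some $k\in\{\ell,\dots,\ell+n\}$ satisfies

$$\sqrt\theta\,\eta_k\le\eta_k(\mathcal M_k)\le\varepsilon\,\eta_\ell .$$

By (16), $\eta_{\ell+n}\le C_{\rm mon}\eta_k\le\eta_\ell/2$. This holds for every $\ell$. Iterating and using (16) once more gives

$$\eta_{\ell+k}\le2C_{\rm mon}2^{-k/n}\eta_\ell\qquad(\ell,k\ge0).\qquad∎$$

### Concentration of the estimator

Diening and Storn [7] observed that optimality for all $\theta<1$ follows if almost all of the estimator is carried by a set of controlled size. They prove such a property for Lagrange elements through fractional Sobolev stability of the Ritz projection. We derive a version of it from the counting theorem. The proof uses the finest common coarsening of two meshes, as in [6].

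**Proposition 8.** *For every $\varepsilon>0$ there is $C_\varepsilon$, independent of $f$, with the following property. If $\mathcal T,\mathcal T_*\in\mathbb T$ and $E(\mathcal T_*)\le E(\mathcal T)$, then some $\mathcal S\subset\mathcal T$ satisfies*

$$\#\mathcal S\le C_\varepsilon\,\#\mathcal T_*,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal S)\le\varepsilon\,\eta_{\mathcal T}.$$

*Proof.* *Step 1: growth under one refinement.* For all $\mathcal T'\in\mathbb T$ and $\mathcal M\subset\mathcal T'$,

$$\#\operatorname{refine}(\mathcal T',\mathcal M)\le C_2\,\#\mathcal T',\qquad C_2=1+2C_{\rm cl}. \tag{17}$$

Indeed, $\mathcal T'$ is reached from $\mathcal T_0$ by repeatedly marking the elements that are not in $\mathcal T'$. The marked simplices are distinct strict ancestors of elements of $\mathcal T'$, so there are at most $\#\mathcal T'-\#\mathcal T_0$ of them. Append the step that marks $\mathcal M$, and apply (1).

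*Step 2: a common coarsening.* Let $\mathcal T_1$ consist of the simplices of $\mathcal T\cup\mathcal T_*$ that are maximal under inclusion. It is a partition of $\Omega$ that both meshes refine.

To see that it is conforming, it suffices to consider intersecting $K,K'\in\mathcal T_1$ with $K\in\mathcal T$ and $K'\in\mathcal T_*$. Since $K'$ is a union of elements of $\mathcal T$, the set $K\cap K'$ is a union of subsimplices of $K$. It is also convex, so it is a single subsimplex of $K$. By symmetry it is a subsimplex of $K'$.

Thus $\mathcal T_1\in\mathbb T$ and $\#\mathcal T_1\le\#\mathcal T_*$. Moreover,
$$E(\mathcal T_1)^2\le E(\mathcal T)^2+E(\mathcal T_*)^2\le2E(\mathcal T)^2,$$
so $\eta_1\lesssim\eta_{\mathcal T}$ by (14).

*Step 3: refining back towards $\mathcal T$.* Put $\mathcal T_{k+1}=\operatorname{refine}(\mathcal T_k,\mathcal T_k\setminus\mathcal T)$. By minimality of $\operatorname{refine}$, we have $\mathcal T_k\le\mathcal T$ for all $k$. Also $\mathcal T_k\setminus\mathcal T\subset\mathcal T_k\setminus\mathcal T_{k+1}$.

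Given $\delta>0$, Theorem 7 provides $k\le n_\delta+1$ with $\eta_k(\mathcal N_k^7(\mathcal T_k\setminus\mathcal T))\le\delta\eta_1$. Lemma 5, applied to $\mathcal T_k\le\mathcal T$, then gives

$$\eta_{\mathcal T}(\mathcal T\setminus\mathcal T_k)\le C_3\,\delta\,\eta_{\mathcal T}.$$

Choose $\delta=\varepsilon/C_3$ and $\mathcal S=\mathcal T\cap\mathcal T_k$. By (17), $\#\mathcal S\le C_2^{n_\delta}\#\mathcal T_*$. ∎

### Proof of Theorem 1, part 3

The remaining argument is standard [5]. Constants may now also depend on $\theta$, $s$ and $C_{\rm mark}$. We may assume $\|u\|_{\mathbb A_s}<\infty$ and $E(\mathcal T_\ell)>0$.

For $k\le\ell$, let $N_k=\lfloor(\|u\|_{\mathbb A_s}/E(\mathcal T_k))^{1/s}\rfloor$. Then $N_k\ge1$, because $E(\mathcal T_k)\le E(\mathcal T_0)\le\|u\|_{\mathbb A_s}$. By the definition of $\|u\|_{\mathbb A_s}$, there is a mesh $\mathcal T_*$ with

$$\#\mathcal T_*\le\#\mathcal T_0+N_k\lesssim N_k,\qquad E(\mathcal T_*)\le(N_k+1)^{-s}\|u\|_{\mathbb A_s}\le E(\mathcal T_k).$$

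Apply Proposition 8 to $\mathcal T_k$ and $\mathcal T_*$ with $\varepsilon=\sqrt{1-\theta}$. The resulting set $\mathcal S$ satisfies the marking criterion (3). Hence

$$\#\mathcal M_k\le C_{\rm mark}\#\mathcal S\lesssim\big(\|u\|_{\mathbb A_s}/\eta_k\big)^{1/s}.$$

By (1) and part 2,

$$\#\mathcal T_\ell-\#\mathcal T_0+1\lesssim\sum_{k\le\ell}\Big(\frac{\|u\|_{\mathbb A_s}}{\eta_k}\Big)^{1/s}\lesssim\Big(\frac{\|u\|_{\mathbb A_s}}{\eta_\ell}\Big)^{1/s}\sum_{k\le\ell}\varrho^{(\ell-k)/s}\lesssim\Big(\frac{\|u\|_{\mathbb A_s}}{\eta_\ell}\Big)^{1/s}.$$

Together with part 1, this proves part 3.

Finally, suppose the algorithm uses elementwise equivalent indicators. Their marking criterion implies (3) with a smaller positive parameter, so part 2 holds. In part 3, apply Proposition 8 with $\varepsilon=c\sqrt{1-\theta}$, where $c>0$ is small enough in terms of the equivalence constants. This completes the proof of Theorem 1. ∎
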